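# The Bardos–Tartar Conjecture for the Navier–Stokes Equations in a Narrow Annulus with No-Slip Walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bardos–Tartar density conjecture is proven for the two-dimensional Navier–Stokes equations with the no-slip condition in every annulus whose radii have ratio at most 1.07. The force is zero or circular. Moreover, the values of solutions which exist for all negative times are dense in the energy space. The main tool is a new Carleman estimate for a time dependent Orr–Sommerfeld operator, valid up to infinite Reynolds number.

## 1. Introduction

The two-dimensional Navier–Stokes equations (NSE) generate a semigroup $S(t)$ on the space $H$ of flows of finite energy. This semigroup is smoothing, so that most states have no past. Bardos and Tartar [4] proved that $S(t)$ is injective and conjectured that its range is dense. In other words, any flow should be approximately attainable at a prescribed time by a choice of the initial state alone.

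**Definition 1.1.** *A solution of the NSE is "complete" if it is defined for all $t\in\mathbb R$. No bound as $t\to-\infty$ is imposed.*

For periodic boundary conditions, Constantin, Foias, Kukavica and Majda [8] proved that the values of complete solutions are dense in a norm weaker than that of $H$. We refer to [9, 12, 15] for further developments. Recently Barnes, Liew and Titi [5] proved the conjecture itself in the periodic case. The global controllability results with no-slip walls, see e.g. [16], use a control acting during the motion and do not apply here. We know of no published proof of the conjecture for a bounded planar domain with the no-slip condition.

Walls cause two difficulties. First, they create vorticity, which destroys the enstrophy identity underlying [8]. Second, a solution which has fine structure at a given time must have been very large earlier. Hence, one has to control no-slip flows at unbounded Reynolds numbers over very many turnover times.

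Our proof has two stages:

1. We construct complete solutions which approach a rapidly oscillating circular flow as $t\to-\infty$. An instability of this flow carries an arbitrary envelope. When viscosity removes the oscillations, their Reynolds stress leaves behind a prescribed velocity field, subject to a smallness condition.
2. Two further generations of short lived waves remove the smallness condition.

Several ideas are borrowed. The instability is that of Meshalkin and Sinai [13], see [10] for the inviscid case. Comparing a growth rate with the energy bound is standard in the theory of nonlinear instability [11], and unstable solutions are started from $t=-\infty$ in, e.g., [3]. Convex weights in time are classical [1]. Low modes are generated by oscillations in [2, 6], and Palasek [14] iterates this mechanism through several scales. The new element is the Carleman estimate of Theorem 4.1. Its weight crosses the unstable spectrum, although the gaps in that spectrum close as the frequency grows.

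**Remark 1.1.** *We do not settle the conjecture for general domains or forces. Circular geometry provides exact solutions of arbitrary size. Narrowness ensures that the instability is almost equally strong at all radii. In particular, the disc and wide annuli are not covered.*

Section 2 states the problem, and section 3 introduces the oscillating flow. Section 4 lists our theorems and derives the density from four of them. These four are proven in sections 5–8. Section 9 is a summary.

## 2. Problem Statement

Let $(r,\theta)$ be polar coordinates, and denote $e_1=e_\theta$, $e_2=e_r$. By scaling, we take the inner radius and the viscosity equal to 1. Thus,
$$\Omega=\{1<r<\rho\},\qquad 1<\rho\le 1.07 .$$
A field $U(r)e_1$ is called *circular*. Given a time independent circular field $f\in C^\infty(\overline\Omega)$, for example $f=0$, consider
$$u_t-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0. \tag{2.1}$$
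Let $H$ and $H_1$ be the closures of the divergence free fields of $C_c^\infty(\Omega)$ in $L^2$ and $H^1$ respectively. Let $\mathcal G$ be the set of values $u(0)$ of complete solutions, and let $\mathcal R$ be its closure in $H$. Clearly $\mathcal G\subset S(t)H$ for all $t>0$.

**Density Problem.** *Prove that $\mathcal R=H$.*

We use the following standard facts, see [7]. If $u_n\rightharpoonup u$ in $H$, then $S(t)u_n\to S(t)u$ in $H_1$ for each $t>0$. Also, $S(t)u\to u$ in $H$ as $t\to0$, and the convergence is in $H_1$ if $u\in H_1$. Since $S(t)\mathcal G\subset\mathcal G$, it follows that
$$S(t)\mathcal R\subset\mathcal R,\quad\text{and $\mathcal R$ contains the weak limits of its sequences.} \tag{2.2}$$

For a compactly supported symmetric $C^1$ tensor $\Sigma$, let $T\Sigma\in H$ be the Leray projection of $-\operatorname{div}\Sigma$. Thus, $(T\Sigma,\phi)=\int\Sigma:\nabla\phi$ for $\phi\in H_1$. Note that $T$ annihilates scalar functions times the identity.

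For circular fields, (2.1) is the linear equation $U_t=U_{rr}+U_r/r-U/r^2+f$. Let $\mathcal C$ consist of the sums of its steady solution and finitely many decaying eigenmodes. These solutions are complete, and their values at $t=0$ are dense among the circular fields of $H$.

## 3. The Carrier Flow

If $U$ is a circular eigenfunction with eigenvalue $K^2$, then $y=r^{1/2}U$ solves $y''+K^2y=\frac34r^{-2}y$ with Dirichlet conditions. Let $K^2$ run over the eigenvalues with even numbers, and set $Y=K(r-1)\in(0,L)$. By Sturm–Liouville asymptotics, the eigenfunction $U_K$ can be normalized so that
$$U_K=r^{-1/2}\sin Y+O(1/K)\ \text{ in }C^3[0,L],\qquad L\in2\pi\mathbb Z+O(1/K). \tag{3.1}$$

Introduce *fast variables* by $x\to Kx$, $u\to u/K$, $\tau=K^2t$. This change preserves $L^2$ norms. Denote
$$s=e^{-\tau}.$$
Fix $U\in\mathcal C$. In fast variables, the *carrier flow* is the complete solution
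$$\bar u=s(U_K+\eta)e_1,\qquad \eta=U(t,r)/(Ks).$$
Since $U$ grows at a fixed exponential rate as $t\to-\infty$, we have for large $K$
$$\|\eta\|_{C^2[0,L]}\le CK^{-1}s^{-9/10},\qquad s\ge1. \tag{3.2}$$
Let $\mathcal Lw=w_\tau-\Delta w+\bar u\cdot\nabla w+w\cdot\nabla\bar u$. Set $\kappa=1/\sqrt3$, fix $m_0$, and consider integers $m$ with
$$|m-\kappa K|\le m_0. \tag{3.3}$$
If $w$ has the stream function $r^{-1/2}\psi(s,Y)e^{im\theta}$, then the curl of $\mathcal Lw$ is $sr^{-1/2}e^{im\theta}P\psi$. Here $P=P_0+P_1$ and
$$P_0\psi=-\partial_sA\psi+iW(A+1)\psi-s^{-1}A^2\psi,\qquad A=\partial_Y^2-\frac{m^2-1/4}{K^2r^2},\qquad W=\frac{mU_K}{Kr}.$$
The second order operator $P_1$ collects the terms with $\eta$. By (3.2), its formal adjoint satisfies
$$\|P_1^*\phi\|_{L^2(0,L)}\le Cs^{-9/10}\|\phi\|_{H^2(0,L)}. \tag{3.4}$$

Freezing $r$ leads to the *cell problem*. This is the unforced NSE on the torus $(\vartheta,Y)\in(\mathbb R/2\pi\mathbb Z)^2$ with the gradient $(\alpha\partial_\vartheta,\partial_Y)$, where
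$$\alpha=\kappa/r\in I=\big[\sqrt{2/7},\sqrt{1/3}\,\big].$$
It has the solution $V^0=(s\sin Y,0)$. Averages over the torus are denoted by $\langle\cdot\rangle$.

Finally, let $\lambda_*=\sqrt{0.067}$. Since $16\cdot0.067>1.07$, we can fix numbers
$$1/4<\gamma_0<\gamma_1<\lambda_*/\sqrt\rho. \tag{3.5}$$

**Remark 3.1.** *The letters $C,c$ stand for positive constants independent of $K$, of time, and of the frequency $N$ used later.*

## 4. Density Analysis

### 4.1. Carleman estimate

**Theorem 4.1.** *There are a compact interval $J\subset(\gamma_0,\gamma_1)$ and numbers $s_0,C$ with the following property. For all large $K$ and all $m$ as in (3.3), there is $\gamma_K\in J$ such that the function*
$$\Phi(s)=\gamma_Ks+2\min(s,K^{6/5})^{1/2}$$
*satisfies*
$$\int s^{-5/3}e^{-2\Phi}\|\phi\|_{H^2(0,L)}^2\,ds\le C\int e^{-2\Phi}\|P^*\phi\|_{L^2(0,L)}^2\,ds. \tag{4.1}$$
*Here $\phi\in C_c^\infty((s_0,\infty)\times[0,L])$ is any function with $\phi=\phi_Y=0$ at $Y=0,L$.*

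### 4.2. The cell problem

**Theorem 4.2.** *There is $a_0>0$ such that, for $\alpha\in I$ and $|a|\le a_0$, the cell problem has a complete solution $V=V^0+aV^1+V^2$ of mean zero with the following properties.*

1. *$V^1$ is independent of $a$, solves the equation linearized at $V^0$, and contains only the harmonics $e^{\pm i\vartheta}$. Also, $V^2=0$ for $a=0$.*
2. *Let $\varrho_*=e^{-\lambda_*s}\min(1,s)^{1/20}$. The derivatives of $V^1$ and $V^2$ of orders $0$ to $6$ in $(\tau,\vartheta,Y,\alpha,a)$ are bounded by $C(1+s)^C\varrho_*$ and $C(1+s)^C\varrho_*^2$ respectively.*
3. *The matrix*
$$\Sigma(\alpha,a)=\int_{\mathbb R}\langle V\otimes V-V^0\otimes V^0\rangle\,d\tau$$
*is diagonal, and $\Sigma_{11}-\Sigma_{22}\le-ca^2$.*

### 4.3. Attainable stresses

**Theorem 4.3** (the main step). *There is $c_0>0$ such that*
$$U+T(h\,e_1\otimes e_1)\in\mathcal R \tag{4.2}$$
*for every circular $U\in H$ and every $h\in C_c^\infty(\Omega)$ with $|h|\le c_0$.*

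**Remark 4.1.** *It is essential that $c_0$ depends neither on $U$ nor on the derivatives of $h$.*

Below $\Theta$ is one of the two phases $r$ and $r+\theta$, and $n$ is a smooth unit field orthogonal to $\nabla\Theta$. The number $N\to\infty$ is an integer, and $o_w$ denotes sequences tending to zero weakly in $L^2$.

**Theorem 4.4.** *Let $v\in H$ and $b\in C_c^\infty(\Omega)$. If $\mathcal R$ contains a sequence $v+Nb\sin(N\Theta)\,n+o_w$, then*
$$v+T\Big(\frac{b^2}{4|\nabla\Theta|^2}\,n\otimes n\Big)\in\mathcal R.$$

### 4.4. The density theorem

**Theorem 4.5.** *The set $\mathcal G$ is dense in $H$ and in $H_1$. In particular, $S(t)H$ is dense in $H$ for every $t>0$.*

**Proof.** We take Theorems 4.3 and 4.4 for granted. For $h\in C_c^\infty(\Omega)$ and a smooth field $e$,
$$T\big(h\cos(N\Theta)\,e\otimes e\big)=Nh\,(e\cdot\nabla\Theta)(e\cdot n)\sin(N\Theta)\,n+o_w. \tag{4.3}$$
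Indeed, minus the divergence of this tensor is $Nh(e\cdot\nabla\Theta)\sin(N\Theta)e+o_w$. Up to $o_w$, its component along $\nabla\Theta$ is a gradient, and its component along $n$ has a compactly supported stream function.

Given $h$, let $\nu(r)\in C_c^\infty(1,\rho)$ satisfy $0\le\nu\le1$ and $\nu=1$ on the support of $h$.

First take $\Theta=r+\theta$, and denote the corresponding $n$ by $n_*$. Both polar components of $n_*$ are nonzero and depend only on $r$. Let $|h|\le c_1$ and $b=2|\nabla\Theta|\nu\sqrt{2c_1+h}$. If $c_1$ is small in terms of $c_0$, then (4.2) and (4.3) give a sequence $U+Nb\sin(N\Theta)n_*+o_w$ in $\mathcal R$. By Theorem 4.4,
$$U+T\big((2c_1\nu^2+h)\,n_*\otimes n_*\big)\in\mathcal R.$$
The field $T(\nu^2n_*\otimes n_*)\in H$ is rotation invariant, hence circular. Absorbing it in $U$, we obtain
$$U+T(h\,n_*\otimes n_*)\in\mathcal R\quad\text{for all circular }U\text{ and all }|h|\le c_1. \tag{4.4}$$

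Next take $\Theta=r$ and $n=e_1$. Let $h\in C_c^\infty(\Omega)$ be arbitrary, and set $b=\nu\sqrt{M^2+4h}$. For a large fixed $M$, the function $b-M\nu=O(1/M)$ is as small as we wish. Apply (4.4) with the circular field $U+NM\nu\sin(Nr)e_1$, and produce the remaining amplitude $b-M\nu$ by (4.3) with $e=n_*$. We obtain a sequence $U+Nb\sin(Nr)e_1+o_w$ in $\mathcal R$. Since $b^2/4=M^2\nu^2/4+h$, Theorem 4.4 shows as above that (4.2) holds for all $h$.

Thus, $\mathcal R$ contains the linear space of all fields (4.2). Let $v\in H$ be orthogonal to this space. Then $\partial_\theta v_\theta+v_r=0$. Together with $\operatorname{div}v=0$, this gives $\partial_rv_r=0$. The normal trace of $v$ vanishes, and so $v_r=0$. Hence, $v$ is circular, and therefore $v=0$. This proves $\mathcal R=H$.

Finally, if $v\in H_1$ and $\mathcal G\ni v_n\to v$ in $H$, then $S(t)v_n\to S(t)v$ in $H_1$. Letting $t\to0$, we obtain the density in $H_1$. $\square$

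## 5. Proof of Theorem 4.1

### 5.1. The spectrum of the inviscid cell problem

For $\alpha\in I$ and $\beta\in[0,1/2]$, define an operator on $\ell^2(\mathbb Z)$ by
$$(B\omega)_j=\frac\alpha2(g_{j+1}\omega_{j+1}-g_{j-1}\omega_{j-1}),\qquad g_j=1-\frac1{\alpha^2+(j+\beta)^2}.$$
This is the Euler operator linearized at $(\sin Y,0)$, acting on vorticities $e^{i\vartheta}\sum\omega_je^{i(j+\beta)Y}$.

**Lemma 5.1.**

*(a) For $\beta=0$, the operator $B$ has an eigenvalue $\lambda(\alpha)>\lambda_*$ with a real, exponentially decaying eigenvector $e^+$ such that $e^+_{-j}=(-1)^je^+_j$.*

*(b) For every $\beta$, at most one eigenvalue has real part greater than $1/4$, and it is real. For $\beta=1/2$ there is none.*

**Proof.** (a) For $\mu>0$ and $j\ge1$, consider the continued fractions $t_j=1/(\mu/g_j+t_{j+1})$. Their entries are at least $\mu$. Hence, they converge, are continuous in $\mu$, and satisfy $\sup_jt_jt_{j+1}<1$. Set
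$$e_0^+=1,\qquad g_je_j^+=-t_jg_{j-1}e^+_{j-1},\qquad e^+_{-j}=(-1)^je^+_j.$$
Then $Be^+=(\alpha\mu/2)e^+$, provided that $2t_1=\mu/|g_0|$.

For large $\mu$ we have $2t_1<\mu/|g_0|$. Since $t_1>(\mu/g_1+g_2/\mu)^{-1}$, the opposite inequality holds at $\mu^2=g_1(2|g_0|-g_2)$. Thus, there is a root above this value. Using $g_2\le10/13$, we obtain
$$4\lambda(\alpha)^2>\frac{\alpha^2}{1+\alpha^2}\Big(2-\frac{36}{13}\alpha^2\Big).$$
The right hand side is concave in $\alpha^2$. At the ends of $I$ it equals $220/819$ and $7/26$, and both numbers exceed $0.268=4\lambda_*^2$.

(b) The substitution $x_j=|g_j|^{1/2}\omega_j$ takes eigenvectors with nonzero eigenvalues to eigenvectors of a real tridiagonal matrix. Its symmetric part couples $j$ with $j+1$ only if $g_jg_{j+1}<0$, and then with the entry $\pm c_j$, where $c_j=\frac\alpha2|g_jg_{j+1}|^{1/2}$. We have $g_0<0$, and $0<g_j<1$ for $j\ne0,-1$. If $g_j<0$, then, with $y=|j+\beta|$ and $d=\alpha^2+y^2$,
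$$\alpha^2|g_j|=1+y^2-d-y^2/d\le(1-y)^2.$$

If $g_{-1}<0$, the positive eigenvalues of the symmetric part are $c_0\le(1-\beta)/2$ and $c_{-2}\le\beta/2$. This settles the case $\beta=1/2$. If $g_{-1}\ge0$, the only positive eigenvalue is $(c_0^2+c_{-1}^2)^{1/2}$. It is at most $1/2$, because $g_1+g_{-1}\le19/31+1/4<1$.

In both cases the positive eigenvalues sum to at most $1/2$. Taking the trace over the span of two eigenvectors, we see that two different eigenvalues of $B$ cannot both have real part above $1/4$. Since $B$ is real, (b) follows. $\square$

For $\operatorname{Re}\lambda>0$, consider Hill's equation
$$\chi''=\Big(\alpha^2+\frac{i\alpha\sin Y}{\lambda-i\alpha\sin Y}\Big)\chi. \tag{5.1}$$
Let $D(\lambda)$ be half the trace of its monodromy matrix $(M_{ij})$. It is holomorphic, real for real $\lambda$, and tends to $\cosh2\pi\alpha$ at infinity. Expanding $\chi''-\alpha^2\chi$ in a Fourier series after the shift $Y\to Y+\pi$, we see that $D(\lambda)=\cos2\pi\beta$ exactly when $\lambda$ is an eigenvalue of $B$.

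Hence, in the half plane $\operatorname{Re}\lambda>1/4$, the function $D$ takes values in $[-1,1]$ only at real points, omits $-1$, and equals 1 only at $\lambda(\alpha)$. In particular, $D>1$ to the right of $\lambda(\alpha)$. A critical point at $\lambda(\alpha)$, or at a real point where $|D|<1$, would give nonreal preimages of $(-1,1)$. Therefore,
$$-1<D(\lambda)<1,\quad D'(\lambda)\ne0\qquad\text{for }1/4<\lambda\le\lambda_*. \tag{5.2}$$

### 5.2. The Rayleigh equation in the annulus

Let $\lambda=\gamma+i\xi$, and consider on $(0,L)$ the equation
$$A\chi-\frac{iW}{\lambda-iW}\chi=g. \tag{5.3}$$
Up to $O(1/K)$, its coefficient is that of (5.1) with the parameters $(\kappa/r,\lambda\sqrt r)$. The entry $M_{12}$ has a nonzero limit as $\lambda\to\infty$, and so it has finitely many zeros with $\operatorname{Re}\lambda\ge1/4$. Choose a nondegenerate compact interval $J\subset(\gamma_0,\gamma_1)$ so that $M_{12}\ne0$ for $\gamma\in J$ and $r=1,\rho$. Denote $[\chi]^2=|\chi(0)|^2+|\chi(L)|^2$.

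**Lemma 5.2.** *There are a constant $C_0$ and numbers $\gamma_K$, tending to the midpoint $\gamma_*$ of $J$, such that solutions of (5.3) satisfy*
$$\|\chi\|_{H^2}+\ell^{1/2}[\chi']\le C\big(\ell\|g\|_{L^2}+\ell^{1/2}[\chi]\big) \tag{5.4}$$
*in each of the following cases:*

*(a) $\gamma\in J$, $1\le\ell\le K/C_0$ and $|\xi|\ge1/\ell$;*

*(b) $\gamma=\gamma_K$, $\ell\ge K$ and $\xi\in\mathbb R$.*

**Proof.** Let $e^{\pm2\pi k(r,\lambda)}$, $\operatorname{Re}k\ge0$, be the Floquet multipliers of the equation with frozen $r$. By (3.5) and subsection 5.1, they are uniformly separated, and
$$c\min(1,|\xi|)\le\operatorname{Re}k\le C|\xi|.$$
Treating the two signs of $\xi$ separately, expand $(\chi,\chi')$ in the periodic factors of the two Floquet solutions of the first order system. This change of basis, its inverse and its $r$-derivative are bounded. Since $dr/dY=1/K$, the coordinates satisfy
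$$Z_1'=-kZ_1+F_1,\qquad Z_2'=kZ_2+F_2,\qquad |F|\le C(|g|+|Z|/K). \tag{5.5}$$
The condition $M_{12}\ne0$ means that no Floquet solution vanishes on $2\pi\mathbb Z$. Hence, by (3.1), at each wall $|Z_1|\le C(|Z_2|+|\chi|)$ and $|Z_2|\le C(|Z_1|+|\chi|)$.

In case (a), integration of (5.5) gives
$$\ell^{-1}\|Z_1\|^2\le C\big(|Z_1(0)|^2+\ell\|F\|^2\big),\qquad |Z_1(L)|^2\le e^{-cL/\ell}|Z_1(0)|^2+C\ell\|F\|^2.$$
The same holds for $Z_2$ with the walls exchanged. For large $C_0$, both $e^{-cL/\ell}$ and $\ell/K$ are small. Therefore,
$$\ell^{-1}\|Z\|^2+[Z]^2\le C\big([\chi]^2+\ell\|g\|^2\big).$$
Together with (5.3), this is (5.4).

For (b), let $\lambda=\gamma_*+z/K$ with $|z|<3C_0$. Then $\operatorname{Re}k=O(1/K)$, and by (5.5) the propagator of (5.3) is bounded on $[0,L]$. Let $d_K(z)=\chi(L)$, where $g=0$, $\chi(0)=0$ and $\chi'(0)=1$. The functions $d_K$ are holomorphic and uniformly bounded. Case (a) gives $|d_K(iC_0)|\ge c$. Thus, they form a normal family with no zero limit.

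Consequently, there are $x_K\in[0,1]$ such that $|d_K(x_K+iy)|\ge c$ for $|y|\le C_0$. Set $\gamma_K=\gamma_*+x_K/K$. For $|\xi|\le C_0/K$, variation of constants yields
$$\sup(|\chi|+|\chi'|)\le C\big([\chi]+K^{1/2}\|g\|\big),$$
which implies (5.4) with $\ell=K$. For other $\xi$, use (a). Finally, (5.4) persists when $\ell$ is increased. $\square$

### 5.3. A local estimate with viscosity

In this subsection, $\|\cdot\|_j$ is the norm of $L^2(\mathbb R_s;H^j(0,L))$, and $[\cdot]$ includes the $L^2$ norm in $s$. Primes denote $\partial_Y$.

**Lemma 5.3.** *Let $\sigma$ and $K$ be large, and let $\varphi$ be smooth with $\varphi=\varphi'=0$ at the walls. Assume one of the following:*

*(a) $\sigma\le K^{6/5}$, $\ell=\sigma^{4/5}$, $\gamma\in J$, and $\varphi$ is supported in $|s-\sigma|\le\ell$;*

*(b) $\sigma\ge K^{6/5}$, $\ell=\sigma^{5/6}$, $\gamma=\gamma_K$, and $\varphi$ is supported in $\sigma/2\le s\le4\sigma$.*

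*Then $\|\varphi\|_2\le C\ell\|F\|_0$, where $F=e^{-\gamma s}P_0^*(e^{\gamma s}\varphi)$.*

**Proof.** We have
$$F=A\chi-iW\varphi,\qquad \chi=(\partial_s+\gamma-iW-s^{-1}A)\varphi. \tag{5.6}$$
At the walls, $\chi=-s^{-1}\varphi''$ and $\chi'=-s^{-1}\varphi'''$. Let $E^2=\|\varphi\|_2^2+\sigma^{-1}\|\varphi'''\|_0^2$.

For $j=0,1,2$ in turn, differentiate the formula for $\chi$ $j$ times, multiply by $\partial_Y^j\bar\varphi$, integrate and take real parts. A boundary term appears only for $j=2$. We obtain
$$E^2\le C\|\chi\|_2E+C[\chi'][\varphi''].$$
The trace inequality gives $[\varphi'']\le C\sigma^{1/4}E$. Hence,
$$E\le C\big(\|\chi\|_2+\sigma^{1/4}[\chi']\big),\qquad [\chi]\le C\sigma^{-3/4}E. \tag{5.7}$$

Apply the Fourier transform in $s$ to (5.6) and eliminate $\hat\varphi$, keeping $s^{-1}A\varphi$ as a source. Then $\hat\chi(\xi,\cdot)$ solves (5.3) with
$$g=\hat F+\frac{iW}{\lambda-iW}\,\widehat{s^{-1}A\varphi},\qquad \|g\|_0\le\|F\|_0+C\sigma^{-1}E.$$
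In case (b), (5.4) holds for all $\xi$. In case (a) it holds for $|\xi|\ge1/(2\ell)$, since $2\ell\le2K^{24/25}\le K/C_0$. The remaining frequencies can be omitted. Indeed, by the Cauchy–Schwarz inequality, a Hilbert space valued function supported in an interval of length $2\ell$ has at most the fraction $1/\pi$ of its squared norm in $|\xi|<1/(2\ell)$. This applies to $\chi$ and to the traces of $\chi'$.

Since $\sigma^{1/4}\le\ell^{1/2}$, (5.4) and (5.7) give in both cases
$$E\le C\ell\|F\|_0+C\big(\ell\sigma^{-1}+\ell^{1/2}\sigma^{-3/4}\big)E.$$
The last term is absorbed for large $\sigma$. $\square$

### 5.4. Gluing the local estimates

Denote $s_1=K^{6/5}$, $X(s)=e^{-2\Phi}\|\phi\|_{H^2}^2$ and $Q(s)=e^{-2\Phi}\|P_0^*\phi\|_{L^2}^2$.

For $s_0\le\sigma\le s_1$, let $l(s)$ be the tangent to $\gamma_Ks+2\sqrt s$ at $\sigma$. Its slope is in $J$ if $s_0$ and $K$ are large. With $\ell=\sigma^{4/5}$, we have:

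- $l\ge\Phi$ everywhere;
- $l-\Phi\le C$ on $[\sigma-\sigma^{3/4},\sigma]$;
- $l-\Phi\ge c\sigma^{1/10}$ for $\ell/2\le|s-\sigma|\le\ell$.

Apply Lemma 5.3(a) to $\nu e^{-l}\phi$, where the cutoff $\nu(s)$ equals 1 for $|s-\sigma|\le\ell/2$. The commutator term is $\nu_se^{-l}A\phi$. Hence,
$$\int_{\sigma-\sigma^{3/4}}^\sigma X\,ds\le C\sigma^{8/5}\int_{|s-\sigma|\le\ell}\big(Q+e^{-cs^{1/10}}X\big)ds.$$
Cover $[s_0,s_1]$ by adjacent intervals $[\sigma-\sigma^{3/4},\sigma]$, starting from $\sigma=s_1$. A point $s$ lies in at most $Cs^{1/20}$ of the corresponding larger intervals. Since $8/5+1/20<5/3$,
$$\int_{s_0}^{s_1}s^{-5/3}X\,ds\le C\int\big(Q+e^{-cs^{1/10}}X\big)ds. \tag{5.8}$$

For $\sigma=2^js_1$, $j\ge0$, take $l=\gamma_Ks+2\sqrt{s_1}\ge\Phi$ and a cutoff equal to 1 on $[\sigma,2\sigma]$ with $|\nu_s|\le C/\sigma$. Lemma 5.3(b) and summation over $j$ give
$$\int_{s_1}^\infty s^{-5/3}X\,ds\le C\int\big(Q+s^{-2}X\big)ds. \tag{5.9}$$
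By (3.4), replacing $P_0^*$ with $P^*$ adds $C\int s^{-9/5}X\,ds$ to the right hand sides. Add (5.8) and (5.9). For large $s_0$, all terms with $X$ on the right are absorbed, and (4.1) follows. $\square$

## 6. Proof of Theorem 4.2

### 6.1. The linear solution

We seek the vorticity of $V^1$ in the form $\operatorname{Re}\big(e^{i\vartheta}\sum\omega_je^{ijY}\big)$, where $\omega$ is real and $\omega_{-j}=(-1)^j\omega_j$. This class is invariant under the linearized equation, which reads
$$-\omega_s=B\omega-s^{-1}\Lambda\omega,\qquad \Lambda=\operatorname{diag}(\alpha^2+j^2),\qquad\beta=0. \tag{6.1}$$

The form $G(\omega,\omega')=\sum g_j\omega_j\omega_j'$ is given by an invertible operator with exactly one negative direction. With respect to $G$, the operator $B$ is skew and $\Lambda$ is symmetric. The vector $e^-_j=(-1)^je^+_j$ has eigenvalue $-\lambda(\alpha)$. Both $e^\pm$ are $G$-null, and $G$ has no two-dimensional null subspace. Hence, $G(e^+,e^-)\ne0$, and $G$ is coercive on the $G$-orthogonal complement of $e^\pm$.

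Write $\omega=pe^++\zeta$ with $G(\zeta,e^-)=0$. On such $\zeta$, the expression $G(\zeta,\zeta)+G(\zeta,e^+)^2$ is the square of an equivalent norm, in which $B$ is dissipative. Also, $\Lambda e^\pm\in\ell^2$ and $G(\Lambda\zeta,\zeta)\ge-C\|\zeta\|^2$. Thus, up to an operator of norm $C/s$, (6.1) is the direct sum of the equation $-p_s=\lambda(\alpha)p$ and of an evolution of $\zeta$ which does not increase the norm as $s$ decreases.

Integrate the equation for $p$ from a large $s_*$, and the one for $\zeta$ from $s=\infty$. Since $0<\lambda_*<\lambda(\alpha)$, this gives a contraction in the norm $\sup_{s\ge s_*}e^{\lambda_*s}\|\omega\|$. Therefore, the solutions with a finite norm form a line, parametrized by $p(s_*)$. A small change of $\alpha$ adds a small bounded operator to (6.1), and so this line depends smoothly on $\alpha$.

Choose a smooth nonvanishing section over $I$ and continue it to all $\tau$. By the energy inequality, it decays like $e^{-\alpha^2\tau}$ as $\tau\to\infty$. Parabolic smoothing on $\tau$-intervals of length $1/(1+s)$ gives the required bounds for its derivatives of any order.

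### 6.2. The nonlinear solution

Let $v$ be a solution of mean zero of the linearized cell problem with the force $\operatorname{div}F$. The stretching term is bounded by $|\langle v_1v_2\cos Y\rangle|\le\frac12\langle|v|^2\rangle$. Use the equivalent norm
$$|v|_*^2=\sum_{i+j\le30}\epsilon^{2j}\|\partial_\vartheta^i\partial_Y^jv\|^2$$
on $H^{30}$. In this norm all commutators with $\sin Y$ and $\cos Y$ are $O(\epsilon)$. Hence,
$$\frac d{d\tau}|v|_*^2+\alpha^2|v|_*^2\le(1+C\epsilon)s|v|_*^2+C|F|_*^2. \tag{6.2}$$
Fix $\epsilon$ with $1+C\epsilon<4\lambda_*$, and note that $\alpha^2>1/5$. If $|F|_*\le(1+s)^j\varrho_*^2$, then integration of (6.2) from $\tau=-\infty$ gives a unique solution with $|v|_*\le C_j(1+s)^j\varrho_*^2$.

The field $V^2$ must solve this equation with $F=-(aV^1+V^2)\otimes(aV^1+V^2)$. For small $a$, the contraction principle gives $V^2=O(a^2)$ in the weighted norm just described. Its derivatives in $\alpha$ and $a$ solve linear equations of the same form, and its $\tau$-derivatives are read off the equation. Each differentiation costs at most two spatial derivatives and a power of $1+s$. This proves items 1 and 2.

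### 6.3. The stress

Both $V^0$ and $V^1$ are invariant under the symmetry
$$(\vartheta,Y,V_1,V_2)\mapsto(\vartheta+\pi,\pi-Y,V_1,-V_2).$$
By uniqueness, so is $V$. Hence, $\Sigma_{12}=0$.

Let $\mathcal E=\langle|V|^2\rangle$ and $\mathcal Z=\langle|\nabla V|^2\rangle$. For $V^0$ both quantities equal $\mathcal E_0=s^2/2$. The energy identity gives $(\mathcal E-\mathcal E_0)_\tau=-2(\mathcal Z-\mathcal E_0)$. Since $\mathcal E-\mathcal E_0\to0$ as $\tau\to\pm\infty$, we have $\int(\mathcal Z-\mathcal E_0)\,d\tau=0$. Therefore,
$$\Sigma_{11}+\Sigma_{22}=\int(\mathcal E-\mathcal Z)\,d\tau.$$
Since $2\alpha>1$, the only nonzero wave vectors shorter than 1 are $(\pm\alpha,0)$. Their velocity has only the second component. Thus, $\mathcal E-\mathcal Z\le\langle V_2^2\rangle$, and so $\Sigma_{11}\le0$. Finally, $\Sigma_{22}=\int\langle V_2^2\rangle\,d\tau\ge ca^2$, because the second component of $V^1$ is not identically zero. $\square$

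## 7. Proof of Theorem 4.3

Let $U\in\mathcal C$. In subsections 7.1 and 7.2 we use fast variables, and $\|\cdot\|$ is the norm of $L^2(K\Omega)$.

### 7.1. Solvability of the linearized equation

**Lemma 7.1.** *Let the field $F$ contain only the angular modes $\pm m$ with $m$ as in (3.3), and let $\|F\|\le e^{-\gamma_1s}$ for $s\ge s_0$. Then, for $s\ge s_0+1$, the equation $\mathcal Lz+\nabla p=F$ has a divergence free no-slip solution such that*
$$\|z(\tau)\|^2+\int_{-\infty}^\tau\|\nabla z\|^2\,d\tau'\le Ce^{-2\gamma_0s}. \tag{7.1}$$

**Proof.** It suffices to treat one mode. Dropping a normalizing factor common to $F$ and $z$, we have to solve $P\psi=g$, where $\|g\|_{H^{-1}}\le Ce^{-\gamma_1s}$. Since $\max J<\gamma_1$, Theorem 4.1 and the Hahn–Banach theorem provide $\psi$ such that
$$\int_{s_0}^\infty e^{2\Phi}\|\psi\|^2_{L^2}\,ds\le C,\qquad \int(\psi,P^*\phi)\,ds=\int(g,\phi)\,ds$$
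for all $\phi$ admitted in (4.1).

Let the cutoff $\nu(s)$ equal 1 for $s\le\sigma+1$ and 0 for $s\ge\sigma+2$. Then $\nu\psi$ solves the same weak equation with the source $\nu g-\nu_sA\psi\in L^2(H^{-2})$. This source also has an energy solution in $C(H_0^1)\cap L^2(H_0^2)$, vanishing for $s\ge\sigma+2$. The two solutions coincide. To see this, test their difference with solutions of $P^*\phi=\phi_0\in C_c^\infty$ which vanish near $s_0$, cut off beyond $\sigma+3$.

The energy inequality on $[\sigma,\sigma+2]$ now gives
$$\sup_{[\sigma,\sigma+1]}\|\psi\|_{H^1}^2+\int_\sigma^{\sigma+1}\|\psi\|_{H^2}^2\,\frac{ds}s\le C\sigma e^{-2\gamma_K\sigma}.$$
Since $\min J>\gamma_0$, summation over unit intervals proves (7.1). $\square$

### 7.2. Construction of a complete solution

Let $a\in C_c^\infty(\Omega)$ be a real trigonometric polynomial in $\theta$ with $|a|\le a_0$. It is fixed as $K\to\infty$. Evaluate all cell functions at
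$$(\tau,\vartheta,Y,\alpha,a)\ \to\ \big(\tau+\tfrac12\ln r,\ \lfloor\kappa K\rfloor\theta,\ K(r-1),\ \kappa/r,\ a(r,\theta)\big), \tag{7.2}$$
and read their components in the frame $e_1,e_2$. The time shift turns $V^0$ into $sr^{-1/2}\sin Y\,e_1$, in agreement with (3.1). Denote $\varrho=e^{-\gamma_1s}\min(1,s)^{1/20}$. By (3.5), the shifted $\varrho_*$, multiplied by any fixed power of $1+s$, is $O(\varrho)$.

Make the substitution (7.2) in the mean zero stream functions and pressures of $aV^1$ and $V^2$. We obtain divergence free fields $w^1,w^2$, vanishing near the walls, and pressures $p^1,p^2$. Let $w=w^1+w^2$. Then
$$w=V-V^0+O(\varrho/K),\qquad |w|+|\nabla w|\le C\varrho.$$
Consider the residuals
$$F^1=\mathcal Lw^1+\nabla p^1,\qquad F^2=\mathcal Lw^2+w\cdot\nabla w+\nabla p^2.$$
Their leading terms cancel by the cell equations. Every other term contains a derivative in a slow variable, the curvature, the field $s\eta$, the error in (3.1), or the difference $\lfloor\kappa K\rfloor/K-\kappa$. Each of these gives a factor $1/K$. Thus, $|F^1|\le C\varrho/K$ and $|F^2|\le C\varrho^2/K$. The area of $K\Omega$ is $O(K^2)$, and so
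$$\|F^1\|\le C\varrho,\qquad\|F^2\|\le C\varrho^2. \tag{7.3}$$

For a suitable $m_0$, Lemma 7.1 applies to $-F^1$ and gives a real field $z$. Let $u_j$ solve the NSE with the value $\bar u+w+z$ at $\tau=-j$, and let $v=u_j-\bar u-w-z$. By (3.1) and (3.2), the eigenvalues of the symmetric gradient of $\bar u$ are at most $(1+C/K)s/2$ in modulus. The constant in Ladyzhenskaya's inequality is scale invariant. Hence, for $s\ge s_0+1$,
$$\frac d{d\tau}\|v\|^2\le\Big(\big(1+\tfrac CK\big)s+C+C\|\nabla z\|^2\Big)\|v\|^2+C\big(\varrho^4+\varrho^2\|z\|^2+\|z\|^2\|\nabla z\|^2\big).$$
By (7.1), the $\tau$-integral of the source over $\sigma\le s\le\sigma+1$ is $O(e^{-4\gamma_0\sigma})$. For large $K$ we have $1+C/K<4\gamma_0$. This is where the bound $1/4$ in (3.5) is needed. Gronwall's inequality gives $\|v\|\le Ce^{-\gamma_0s}$ uniformly in $j$.

Extract a subsequence of $u_j$ converging weakly at all large negative integer times. By section 2, the limit is a complete solution $u$, and
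$$\|u-\bar u-w\|\le Ce^{-\gamma_0s} \tag{7.4}$$
for $s\ge s_0+1$. At later times, the energy inequality and (7.3) give
$$\frac d{d\tau}\|u-\bar u-w\|\le C(\varrho+K^{-2})\|u-\bar u-w\|+C\varrho.$$
Hence, (7.4) holds for all $\tau\le K$.

### 7.3. Passage to the limit

Return to the original variables. For $t\le1/K$, we have in $L^2(\Omega)$
$$u-\bar u=K(V-V^0)+O(e^{-\gamma_0s}),\qquad\bar u=KV^0+O(1+s). \tag{7.5}$$
At $t=1/K$ we have $s=e^{-K}$. Therefore, the fields $u(1/K)\in\mathcal G$ are bounded in $H$, and $\bar u(1/K)\to U(0)$.

For a divergence free $\phi\in C_c^\infty(\Omega)$,
$$\big((u-\bar u)(1/K),\phi\big)=\int_{-\infty}^{1/K}\Big[(u-\bar u,\Delta\phi)+(u\otimes u-\bar u\otimes\bar u,\nabla\phi)\Big]dt.$$
By (7.5), the integrand equals $K^2(V\otimes V-V^0\otimes V^0,\nabla\phi)$ up to
$$O\Big(K(1+s)\varrho+Kse^{-\gamma_0s}+(1+s)e^{-\gamma_0s}\Big).$$
Since $dt=K^{-2}d\tau$ and $\tau\le K$, this error contributes $O(1/K)$. In the main term, the Riemann–Lebesgue lemma and dominated convergence replace the oscillating tensor by its cell average. Thus, by (2.2),
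$$U(0)+T\Sigma(\kappa/r,a)=U(0)+T\big((\Sigma_{11}-\Sigma_{22})\,e_1\otimes e_1\big)\in\mathcal R. \tag{7.6}$$
Since $\mathcal R$ is closed, (7.6) extends to all circular fields in place of $U(0)$ and to all $a\in C_c^1(\Omega)$ with $|a|<a_0$.

By Theorem 4.2, $\Sigma_{11}-\Sigma_{22}=-a^2q(\alpha,a)$, where $q\ge c$ is of class $C^2$. The map $a\mapsto a\sqrt q$ is invertible near 0, uniformly in $\alpha$. Let $|h|\le c_0$, and let $\nu(r)$ be a cutoff as in subsection 4.4. If $c_0$ is small, we can choose $a$ so that $a\sqrt q=\nu\sqrt{2c_0-h}$. Then $\Sigma_{11}-\Sigma_{22}=h-2c_0\nu^2$. The last term contributes only a circular field to (7.6), and (4.2) follows. $\square$

## 8. Proof of Theorem 4.4

Let $u_N\in\mathcal R$ be the given sequence, and let $u(t)=S(t)u_N$. Take the stream function
$$\pm\,b\,|\nabla\Theta|^{-1}e^{-N^2|\nabla\Theta|^2t}\cos(N\Theta),$$
with the sign chosen so that its velocity is
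$$w=Nb\,e^{-N^2|\nabla\Theta|^2t}\sin(N\Theta)\,n+O(e^{-cN^2t}).$$
The terms of order $N^3$ cancel in $w_t-\Delta w$. They also vanish in $w\cdot\nabla w$, because $n\cdot\nabla\Theta=0$. Hence,
$$|\nabla w|+|w_t-\Delta w+w\cdot\nabla w|\le CN^2e^{-cN^2t}.$$
The time integral of the right hand side is bounded, and so is $\|u_N-w(0)\|_{L^2}$. By the energy inequality, $\|u-w\|_{L^2}\le C$ for $0\le t\le1$. In particular, the sequence $u(1/N)\in\mathcal R$ is bounded.

For a divergence free $\phi\in C_c^\infty(\Omega)$, the weak form of (2.1) gives
$$(u(1/N),\phi)=(u_N,\phi)+\int_0^{1/N}(w\otimes w,\nabla\phi)\,dt+O(1/N).$$
The first term tends to $(v,\phi)$. In the second one, the time integral of $N^2e^{-2N^2|\nabla\Theta|^2t}$ tends to $1/(2|\nabla\Theta|^2)$, and $\sin^2(N\Theta)\rightharpoonup1/2$. Thus, $u(1/N)$ converges weakly to the field stated in the theorem. It remains to apply (2.2). $\square$

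## 9. Summary

The Bardos–Tartar conjecture holds with no-slip walls in every annulus whose radii have ratio at most 1.07, for any viscosity and any smooth steady circular force. The approximating solutions can be taken complete, and the density also holds in $H_1$. The proof uses no enstrophy identity in the annulus. Its place is taken by an instability of a circular flow and by a Carleman estimate which is uniform in the frequency and the Reynolds number of that flow. General bounded domains and general forces remain open.
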